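\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Step}[1]{\medskip\noindent{\it Step #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\uU}{\mathbf{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
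\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\title[Classical Groups over Singular Rings]{On the Grothendieck--Serre Conjecture for Classical Groups over Singular Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Grothendieck--Serre conjecture for unitary groups of Azumaya algebras with involution over semilocal rings that contain $\frac12$ but need not be regular. We prove it, in every dimension and for every index, for rings with quotient singularities of odd order, and for rings essentially smooth over a normal surface whose strictly local class groups are odd torsion groups. Conversely, this condition on class groups holds whenever the conjecture is true for all essentially smooth algebras. This determines exactly which surface singularities and which toric singularities satisfy the conjecture. Mixed characteristic is allowed throughout.
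\end{abstract}

\maketitle

\section*{Introduction}

Consider a semilocal domain $R$ with fraction field $F$ and a reductive $R$-group scheme $G$. The following statement goes back to Serre and Grothendieck; see \cite[Rem.~1.11]{Gr}.

\begin{cnj}[Grothendieck--Serre]
If $R$ is regular, then every $G$-torsor with an $F$-point has an $R$-point.
\end{cnj}

Fedorov and Panin \cite{FP}, \cite{Pa} settled the case of rings containing a field. After work of \v{C}esnavi\v{c}ius and Fedorov \cite{Ce}, \cite{CF}, Liu \cite{Liu} settled the case of unramified regular local rings. For ramified rings, Guo \cite{Guo} treated quasi-split groups in dimension $2$, and Tursunbaev \cite{Tu} treated the groups $\mathbf{SO}(q)$ when $2\in R^\times$. For the unitary group $\uU(A,\sigma)$ of an Azumaya algebra with involution, again with $2\in R^\times$, Bayer-Fluckiger, First and Parimala \cite{BFP} proved the conjecture when $\dim R=2$, and when $\dim R\leq 4$ and $\ind A$ is odd; see also \cite{Fi3}.

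All these results assume regularity. Some assumption is needed, since a Brauer class on a normal surface can be generically trivial without being trivial \cite{Gr}, \cite{Oj1}.

\medskip

Our purpose is to find out {\it which singularities can be allowed} for unitary groups. All rings are noetherian and contain $\frac12$. We say that a normal semilocal domain $R$ \emph{satisfies} (GS) if, for every Azumaya $R$-algebra with involution $(A,\sigma)$, the map
\[
\HH^1_{\et}(R,G)\to \HH^1_{\et}(F,G)
\]
is injective both for $G=\uU(A,\sigma)$ and for its neutral component.

A normal domain $R$ has \emph{odd class groups} if $\Cl(R^{\sh}_\fp)$ is an odd torsion group for every prime $\fp$. It has \emph{quotient singularities} if $\Spec R$ has an \'etale covering by schemes $\Spec S_i^{\Gamma_i}$, where $S_i$ is a regular domain and $\Gamma_i$ is a finite group acting freely in codimension $1$. These singularities are \emph{odd}, resp.\ \emph{nilpotent}, if the $\Gamma_i$ can be chosen of odd order, resp.\ nilpotent. The order of $\Gamma_i$ need not be invertible in $R$.

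\begin{thm}\label{TH:main}
A normal semilocal domain $R$ satisfies {\rm(GS)} in each of the following cases:
\begin{enumerate}[label=(\arabic*)]
\item $R$ is regular;
\item $R$ has odd quotient singularities and is essentially of finite type over an excellent ring of dimension $\leq 3$, e.g., a field or $\Z[\frac12]$;
\item $R$ is essentially smooth over an excellent normal domain of dimension $\leq 2$ with odd class groups.
\end{enumerate}
It also satisfies {\rm(GS)} if it has a finite extension of odd degree which is a domain of one of these kinds.
\end{thm}

There is no restriction on $\dim R$ or on $\ind A$. Case (1), which contains the main theorem of \cite{BFP}, comes as a by-product; our subject is the singular cases. The hypothesis on class groups cannot be weakened:

\begin{thm}\label{TH:necessary}
Let $R$ be a normal domain which does not have odd class groups. Then there are a semilocal domain $R'$, essentially smooth over $R$ and with $\dim R'\leq \dim R$, and a unimodular quadratic form over $R'$ which is generically hyperbolic but not hyperbolic.
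\end{thm}

For several classes of singularities, the two theorems give a complete answer.

\begin{cor}\label{CR:iff}
Let $R$ be a normal domain of one of the following kinds:
\begin{enumerate}[label=(\alph*)]
\item an excellent domain of dimension $2$;
\item a log regular local ring, i.e., a toric singularity in the sense of Kato \cite{Ka};
\item a domain with nilpotent quotient singularities, essentially of finite type over an excellent ring of dimension $\leq 3$.
\end{enumerate}
Then all semilocal domains essentially smooth over $R$ satisfy {\rm(GS)} if and only if $R$ has odd class groups.
\end{cor}

For instance, the rational double points with this property are exactly $A_{2n}$, $E_6$ and $E_8$. The surface $x^2+y^3+z^7=0$ has it in characteristic $p>7$ but not in characteristic $0$ (use Lemma~\ref{LM:criterion}).

The equivalence fails for general normal rings of dimension $3$ (Example~\ref{EX:dim3}), and we do not have a criterion covering all singularities. Nor do we address the purity theorem of \cite{BFP}.

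\medskip

Cases (2) and (3) need different methods. In case (2), we extend the odd degree theorem of \cite{BL} and \cite[\S7]{BFP} to finite covers that are not flat, and then to projective quasi-smooth covers. An alteration of the canonical stack of $\Spec R$ supplies such a cover after a finite base change. The idea of lowering the dimension of the fibres by blowing up is due to Panin--Pimenov \cite{PP} and Tursunbaev \cite[Lemma~2.1]{Tu}, who combined it with Gabber's alterations. We use it for derived schemes, in a form suggested by the work of Koll\'ar and Voisin \cite{KV}.

In case (3), the main point is dimension $2$. We show that a generically trivial Witt class is a sum of transfers of Koszul forms supported at the closed points, and that each of these vanishes. The passage to smooth algebras combines a quasi-finite presentation, in the spirit of Gillet--Levine \cite{GL}, with the trace argument of Ojanguren--Panin \cite{OP}. The ring in Theorem~\ref{TH:necessary} has two closed points, as in Ojanguren's example \cite{Oj1}.

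\medskip

Section~\ref{sec:prelim} collects facts about torsors. Sections~\ref{sec:Springer} and~\ref{sec:quotient} deal with covers of odd degree and with cases (1) and (2). Sections~\ref{sec:surfaces}--\ref{sec:smooth} are devoted to case (3). Theorem~\ref{TH:necessary} is proved in Section~\ref{sec:necessity}, and Section~\ref{sec:conclusion} completes the remaining proofs.

\subsection*{Notation}
Rings are commutative and noetherian, and \emph{$2$ is a unit in each of them}. In particular, finite purely inseparable field extensions have odd degree. An \emph{odd torsion group} is an abelian group whose elements have odd order. An algebra is \emph{essentially smooth} if it is a localization of a smooth one. The degree of an extension of domains is that of the fraction fields. We write $k(y)$ for the residue field at $y$ and $\Cl$ for the divisor class group. A flat local homomorphism of normal local domains is injective on $\Cl$.

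Azumaya algebras with involution are as in \cite[\S1.1]{BFP}, so $\sigma$ may be orthogonal, symplectic or unitary. Hermitian spaces are unimodular, and $W(A)$ is their Witt group. From now on, $\uU=\uU(A,\sigma)$ and $G$ is its neutral component.

\section{Preliminaries}\label{sec:prelim}

In this section, $R$ is semilocal and $(A,\sigma)$ is an Azumaya $R$-algebra with involution.

\subsection{Hermitian Spaces and Torsors}\label{subsec:torsors}
Put $V_0=(A,\langle 1\rangle)$. The $\uU$-torsors are the schemes $\Isom(V_0,V)$, where $V$ is \'etale locally isometric to $V_0$. We use two known facts.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} Witt equivalent spaces of the same rank are isometric, and Witt trivial spaces are hyperbolic \cite[Theorem~2.8]{Fi1}. Thus $\Isom(V_0,V)$ is trivial if and only if $[V]=[V_0]$ in $W(A)$.
\item\label{H2} We have $G=\uU$ unless $\sigma$ is orthogonal. In that case, $\uU\smallsetminus G$ is a $G$-torsor, and it is trivial if and only if $[A]=0$ in $\Br R$. (The ``only if'' part is \cite{Fi2}; for the converse, take a reflection.)
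\end{enumerate}

Let $\phi\in R[t]$ be monic of degree $n$, let $T=R[t]/(\phi)$, and let $s:T\to R$ be the coefficient of $t^{n-1}$. The form $s(xy)$ is unimodular, so it defines a transfer $s_*:W(A_T)\to W(A)$ commuting with base change. This does not require $R$ to be semilocal. If $n$ is odd, then $1,\dots,t^{(n-3)/2}$ span a totally isotropic summand $L$ with $L^\perp/L\cong\langle 1\rangle$. This gives Scharlau's formula
\begin{equation}\label{EQ:Scharlau}
s_*(b_T)=b\qquad(b\in W(A),\ n\text{ odd}),
\end{equation}
which also holds for skew-hermitian forms.

\begin{lem}\label{LM:monogenic}
If $n$ is odd and $E$ is a $G$-torsor with $E(T)\neq\emptyset$, then $E(R)\neq\emptyset$.
\end{lem}

\begin{proof}
We may assume that $R$ is connected. By \eqref{EQ:Scharlau} and \ref{H1}, the $\uU$-torsor induced by $E$ is trivial. So either $E$ is trivial, or $\sigma$ is orthogonal and $E\cong\uU\smallsetminus G$. In the second case $[A_T]=0$ by \ref{H2}. Then $[A]$ is killed by $n$ and by $2$, so $E$ is trivial by \ref{H2}.
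\end{proof}

\begin{remark}\label{RM:reduction}
To prove (GS) for a normal domain $R$, it suffices to show that generically trivial $G$-torsors are trivial for all $(A,\sigma)$. Indeed, if $E$ is a $\uU$-torsor, then $E/G$ is finite over $R$, so an $F$-point of $E$ determines an $R$-point of $E/G$. The fibre over that point is a generically trivial $G$-torsor contained in $E$. Injectivity then follows by twisting, which preserves the class of groups considered.
\end{remark}

\subsection{Compactifying a Torsor}
The scheme of Lagrangians of a hermitian space is smooth and projective. \'Etale locally, it is a disjoint union of ordinary, symplectic or orthogonal Grassmannians.

\begin{lem}\label{LM:P}
Every $G$-torsor $E$ is open in a smooth projective $R$-scheme $P$ with the following property. If $B$ is a semilocal $R$-algebra with $P(B)\neq\emptyset$, then $E(B)\neq\emptyset$, and $E(B)\to E(B/I)$ is onto for every ideal $I$.
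\end{lem}

\begin{proof}
Write $E\subseteq\Isom(V_0,V)$. Taking graphs embeds $E$ as an open subscheme of the scheme $\Lambda$ of Lagrangians of $V\perp -V_0$. The fibres of $E$ are geometrically connected, so $E$ determines a section of the Stein factorization of $\Lambda$. Let $P$ be the preimage of this section. Then $E$ is fibrewise dense in $P$, and $P$ is the scheme of parabolic subgroups of a fixed type in the neutral component $H$ of the isometry group of $V\perp-V_0$.

Let $Q\subseteq H_B$ be a $B$-point of $P$. Choose an opposite parabolic subgroup, and let $N$, $N^-$ be the two unipotent radicals. By \cite[XXVI, Cor.~5.2]{SGA3}, we have $P(C)=N(C)N^-(C)\cdot Q$ for every semilocal $B$-algebra $C$. Since $N$ and $N^-$ are successive extensions of vector groups, $P(B)\to P(B/J)$ is onto for every ideal $J$. Moreover, $E$ has a point over each residue field $k$ of $B$. This is Lang's theorem if $k$ is finite, and follows from the rationality of $P_k$ otherwise.

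Now take a point of $E(B/I)$, where we allow $I=B$, and points of $E(B/\fm)$ for the maximal ideals $\fm\nsupseteq I$. Lift them simultaneously to $P(B)$. The lift sends all closed points into $E$, so it belongs to $E(B)$.
\end{proof}

\section{Springer's Theorem for Finite Covers}\label{sec:Springer}

Call a finite $R$-algebra $B$ an \emph{odd cover} if every prime of $R$ lies under a prime of $B$ with odd residue degree. Locally free algebras of odd rank are odd covers.

\begin{lem}\label{LM:odd-cover}
If $R\subseteq B$ is a finite extension of domains of odd degree and $R$ is normal, then $B$ is an odd cover.
\end{lem}

\begin{proof}
Let $L$ be the fraction field of $B$ and $N/F$ a normal closure of $L$. Then $H'=\Aut(N/L)$ has odd index in $H=\Aut(N/F)$. Let $\fP$ be a prime of the integral closure of $R$ in $N$ lying over a given prime $\fp$. Its stabilizer $H_\fP$ has an orbit of odd length on $H/H'$. After conjugating $\fP$, we may therefore assume that $H_\fP\cap H'$ has odd index in $H_\fP$. The extension $k(\fP)/k(\fp)$ is normal, and $H_\fP$ maps onto its automorphism group. As $H_\fP\cap H'$ fixes $k(\fP\cap B)$, this field has odd separable degree, hence odd degree, over $k(\fp)$.
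\end{proof}

\begin{prp}\label{PR:odd-descent}
Let $B$ be an odd cover of a semilocal ring $R$, and let $E$ be a $G$-torsor over $R$. If $E(B)\neq\emptyset$, then $E(R)\neq\emptyset$.
\end{prp}

\begin{proof}
We first note a patching property. Let $C=C_1\times_{C_{12}}C_2$ be a fibre product of semilocal $R$-algebras with $C_1\to C_{12}$ onto. If $E(C_1)$ and $E(C_2)$ are nonempty, then so is $E(C)$. Indeed, $E$ is affine, and $E(C_1)\to E(C_{12})$ is onto by Lemma~\ref{LM:P}.

By noetherian induction, we may assume that $E(R/I)\neq\emptyset$ for all $I\neq 0$. If $R$ is not reduced, we are done because $E$ is smooth. Suppose that $R$ is reduced but not a domain. Let $\fp$ be a minimal prime and $I$ the intersection of the others. Then $R=R/\fp\times_{R/(\fp+I)}R/I$, and patching applies.

So let $R$ be a domain. Replace $B$ with a quotient which is a domain of odd degree over $R$; we only retain that $E(B)\neq\emptyset$. Choose $\theta_1,\dots,\theta_r\in B$ generating its fraction field over $F$. Multiplying them in turn by nonzero elements of $R$, we arrange that the minimal polynomial of $\theta_i$ over $F(\theta_1,\dots,\theta_{i-1})$ has coefficients in $R[\theta_1,\dots,\theta_{i-1}]$. Then $T=R[\theta_1,\dots,\theta_r]$ is reached from $R$ by a tower of extensions as in Lemma~\ref{LM:monogenic}. There is $0\neq c\in R$ with $cB\subseteq T$, and
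\[
T=B\times_{B/cB}T/cB .
\]
Since $T/cB$ is an $R/cR$-algebra, patching gives $E(T)\neq\emptyset$. Now apply Lemma~\ref{LM:monogenic}.
\end{proof}

\section{Quotient Singularities}\label{sec:quotient}

\subsection{Quasi-Smooth Covers}
We shall pull back a local complete intersection morphism along a non-flat map, so we need derived schemes; see \cite{KR}. A derived $R$-scheme $Y$ is \emph{quasi-smooth of virtual dimension $n$} if it is locally the derived zero locus of $r$ functions on a smooth $R$-scheme of relative dimension $n+r$. If its fibres have dimension $\leq n$, then these functions form a regular sequence on each fibre, and $Y$ is an ordinary flat $R$-scheme.

We call $Y$ \emph{projective} if its classical truncation is proper and some line bundle $L$ on $Y$ is ample on the truncation. The homotopy sheaves of $\OO_Y$ are coherent, and almost all vanish. By Serre vanishing, for any line bundle $N$ and $m\gg0$, the sections of $N\otimes L^m$ lift from the truncation to $Y$. They then define a closed immersion of $Y$ into a projective space.

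Let $Y\hookrightarrow M$ be a quasi-smooth closed immersion of virtual codimension $c\geq1$. Its derived blow-up $Y'\to M$ commutes with base change, is the usual blow-up when $Y$ and $M$ are classical, and is locally a pullback of $\mathrm{Bl}_0\mathbb{A}^c$ \cite[\S4.1]{KR}. Thus it is quasi-smooth of virtual dimension $0$ and is an isomorphism away from $Y$. Its exceptional divisor $D$ is a $\mathbb{P}^{c-1}$-bundle over $Y$, and $\OO(-D)$ is relatively ample.

\begin{prp}\label{PR:quasi-smooth}
Let $R$ be a semilocal domain and $P$ a smooth projective $R$-scheme of constant relative dimension. Let $Y\to P$ be an $R$-morphism, where $Y$ is projective and quasi-smooth of virtual dimension $0$, and $Y_F$ is finite of odd degree. Then $P(T)\neq\emptyset$ for some locally free $R$-algebra $T$ of odd rank.
\end{prp}

\begin{proof}
Consider all projective quasi-smooth $Y$, of any virtual dimension $n\geq 0$, such that $Y$ maps to $P$, $\dim Y_F= n$, and $Y$ carries line bundles $L_1,\dots,L_n$ whose intersection number on $Y_F$ is odd. Let $n+e$ be the largest dimension of a fibre of $Y$. Choose $Y$ with $(e,n)$ lexicographically minimal.

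Suppose that $e>0$. By multilinearity, we may assume that each $L_i$ is the pullback of $\OO(1)$ along a morphism $Y\to\mathbb{P}^{N_i}$. Together with a projective embedding of $Y$, these morphisms give a quasi-smooth closed immersion
\[
Y\hookrightarrow M=P\times\mathbb{P}^{N_0}\times\dots\times\mathbb{P}^{N_n}
\]
of virtual codimension $c\geq1$, and the $L_i$ extend to $M$. The blow-up $Y'$ is projective and quasi-smooth of virtual dimension $n+c$, and it maps to $P$. Its fibres have dimension at most $\max\{n+c,\,n+e+c-1\}$. Its generic fibre is an ordinary blow-up along a regular immersion, so
\[
(L_1\cdots L_n\cdot D^c)_{Y'_F}=(-1)^{c-1}(L_1\cdots L_n)_{Y_F}.
\]
This contradicts the minimality of $e$.

Thus $e=0$, and $Y$ is a flat projective scheme. Suppose that $n>0$. We may assume that $L_n$ is ample. For a large odd $m$, some section of $L_n^m$ vanishes on no irreducible component of a closed fibre. By semicontinuity, all fibres of its zero scheme have dimension $\leq n-1$. This zero scheme, with $L_1,\dots,L_{n-1}$, contradicts the minimality of $n$. So $n=0$, and $Y$ is finite and flat of odd degree.
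\end{proof}

\subsection{The Canonical Stack}
We use Gabber's alteration theorem in Temkin's form \cite[Theorem~1.2.5]{Te}. An integral scheme of finite type over an excellent ring of dimension $\leq3$ has a projective alteration with regular source, whose degree is divisible only by primes that are not invertible on the scheme.

\begin{thm}\label{TH:quotient}
A ring $R$ as in Theorem~\ref{TH:main}(2) satisfies {\rm(GS)}.
\end{thm}

\begin{proof}
Write $X=\Spec R$, $Y_i=\Spec S_i$ and $X_i=Y_i/\Gamma_i$, with finitely many indices $i$. By purity of the branch locus, the normalization $Y_{ij}$ of $Y_i\times_XY_j$ is \'etale over both factors. The $Y_{ij}$ form an \'etale groupoid on $\bigsqcup Y_i$. Its quotient is Vistoli's canonical stack $\XX$ \cite[\S2]{Vi}. This is a regular Deligne--Mumford stack with $\XX\times_XX_i=[Y_i/\Gamma_i]$ and $\XX_F=\Spec F$.

\Step{1}
Let $N/F$ be a finite Galois extension containing the function fields of all the $Y_i$. Let $F'$ be the fixed field of a Sylow $2$-subgroup, $R'$ the integral closure of $R$ in $F'$, and $Z=\Spec R'$. We claim that $Z\to X$ lifts to $\XX$.

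At a generic point of $Z\times_XX_i$, the $\Gamma_i$-torsor defined by $Y_i$ is split by a Galois $2$-extension. Since $|\Gamma_i|$ is odd, this torsor is trivial. By normality, we obtain $X_i$-morphisms $Z\times_XX_i\to Y_i$. On an overlap, two of them induce a unique morphism to $Y_{ij}$. These data define a morphism $Z\to\XX$, which is finite.

\Step{2}
Let $E$ be a $G$-torsor with an $F$-point, and let $P$ be as in Lemma~\ref{LM:P}. Take the closure of the resulting $F'$-point in $P_Z$ and apply the alteration theorem to a model of finite type. This gives a regular integral projective $Z$-scheme $\tilde{Z}$, generically finite of odd degree, with a morphism to $P$. Both $\tilde Z$ and $\XX$ are regular, so $\tilde{Z}\to\XX$ is a local complete intersection morphism of virtual dimension $0$.

Let $Y$ be the derived fibre product $\tilde{Z}\times_{\XX}Z$. It is quasi-smooth of virtual dimension $0$ over the second factor. It is finite over $\tilde{Z}$, so it is projective and maps to $P_Z$. Its generic fibre is $\Spec(k(\tilde{Z})\otimes_FF')$, which has odd degree over $F'$. By Proposition~\ref{PR:quasi-smooth} and Lemma~\ref{LM:P}, $E$ has a point over a locally free $R'$-algebra of odd rank. By Lemma~\ref{LM:odd-cover}, that algebra is an odd cover of $R$. Proposition~\ref{PR:odd-descent} and Remark~\ref{RM:reduction} finish the proof.
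\end{proof}

\begin{cor}\label{CR:regular}
Every regular semilocal domain $R$ satisfies {\rm(GS)}.
\end{cor}

\begin{proof}
Theorem~\ref{TH:quotient} covers the rings essentially of finite type over $\Z[\frac12]$. In characteristic $p$, Popescu's theorem makes $R$ a filtered colimit of smooth $\mathbb{F}_p$-algebras, and a limit argument applies.

In characteristic $0$, we use \cite[Lemma~5.3]{Tu}, a semilocal supplement to \cite{Po}, which states the following. Let $0\neq a\in R$ lie in exactly one maximal ideal, and let $H$ be a $\Z[\frac12][\tau]$-algebra of finite type which is smooth where $\tau\neq0$. Then any homomorphism $H\to R$ with $\tau\mapsto a$ factors through a regular semilocal domain essentially of finite type over $\Z[\frac12]$.

Let $E$ be a generically trivial $G$-torsor. The triple $(A,\sigma,E)$ is an \'etale form of a split triple over $\Z[\frac12]$, whose automorphism group $\mathbf{H}$ is an extension of a finite \'etale group by a reductive group. Embed $\mathbf{H}$ in $\mathbf{GL}_N$. As $R$ is semilocal, the triple is pulled back from a triple $(A_0,\sigma_0,E_0)$ over the smooth affine scheme $\Spec B=\mathbf{GL}_N/\mathbf{H}$.

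By induction on the number of maximal ideals, $E$ has a point over $R[1/a]$, where $a\neq0$ lies in at most one maximal ideal. We may assume that $a$ is not a unit. Let $x_1,\dots,x_n$ generate $\OO(E_0)$ over $B$, and put
\[
H=B[\tau,\tau^mx_1,\dots,\tau^mx_n]\subseteq\OO(E_0)[\tau^{\pm1}].
\]
For $m\gg0$, our point defines $H\to R$ with $\tau\mapsto a$. Factor this map through a domain $R_0$ as above. Since $\tau\neq0$ in $R_0$, the torsor $E_0$ is generically trivial over $R_0$. It is therefore trivial over $R_0$, and so over $R$.
\end{proof}

\section{Surface Singularities with Odd Class Groups}\label{sec:surfaces}

Let $\OO$ be an excellent normal local ring of dimension $2$ with residue field $k$. By \cite{Li2}, there is a projective resolution $Y\to\Spec\OO$ whose reduced closed fibre $C$ is a strict normal crossings divisor. A bar denotes base change to $\OO^{\sh}$. Let $C_1,\dots,C_n$ be the components of $\bar{C}$, and let $M=(C_i\cdot C_j)$, with degrees taken over the separable closure of $k$. This matrix is negative definite. The next lemma rests on Lipman's description of the class group \cite[\S14]{Li1}.

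\begin{lem}\label{LM:criterion}
The ring $\OO$ has odd class groups if and only if:
\begin{enumerate}[label=(\roman*)]
\item $\det M$ is odd;
\item $\HH^1_{\et}(\bar{C},\mu_2)=0$;
\item $\HH^1(Y,\OO_Y)=0$, or $k$ has positive characteristic.
\end{enumerate}
In this case, every domain of dimension $\leq2$ essentially smooth over $\OO$ has odd class groups.
\end{lem}

\begin{proof}
We have $\Cl(\OO^{\sh})=\Pic(\bar{Y})/\langle C_1,\dots,C_n\rangle$. Let $\Pic^0(\bar{Y})$ be the kernel of the multidegree $\Pic(\bar{Y})\to\Z^n$. Its cokernel has odd order, since closed points of $\bar{C}$ have odd degree and effective Cartier divisors on $\bar{C}$ lift to $\bar{Y}$. So there is an exact sequence
\[
0\to\Pic^0(\bar{Y})\to\Cl(\OO^{\sh})\to\Z^n/M\Z^n
\]
whose last map has a cokernel of odd order. Thus $\Cl(\OO^{\sh})$ is odd torsion if and only if (i) holds and $\Pic^0(\bar{Y})$ is odd torsion.

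By the Kummer sequence and proper base change, the $2$-torsion of $\Pic^0(\bar{Y})$ is $\HH^1_{\et}(\bar{C},\mu_2)$. Assume that it vanishes. Then the smooth connected group $\mathbf{Pic}^0_{\bar{C}}$ has no $2$-torsion, so it is unipotent. For a sufficiently large thickening $Z$ of $\bar{C}$, we have $\Pic^0(\bar{Y})=\Pic^0(Z)$ and $\HH^1(\bar{Y},\OO_{\bar Y})=\HH^1(Z,\OO_Z)$. The kernel of $\Pic(Z)\to\Pic(\bar{C})$ has a finite filtration by quotients of vector spaces. So if $k$ has characteristic $p$, a power of $p$ kills $\Pic^0(\bar{Y})$. In characteristic $0$, the group $\mathbf{Pic}^0_Z$ is a vector group with Lie algebra $\HH^1(Z,\OO_Z)$, and its points are torsion only if it is zero. This proves the equivalence.

For the last assertion, we need only consider an essentially smooth local homomorphism $\OO\to\OO'$ with $\dim\OO'=2$. Then $Y_{\OO'}$ is a resolution whose closed fibre arises from that of $Y$ by a separable field extension. Conditions (i)--(iii) are unchanged.
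\end{proof}

\begin{lem}\label{LM:odd-point}
If $\OO$ has odd class groups, then $C$ has a closed point of odd degree over $k$.
\end{lem}

\begin{proof}
The dual graph of $\bar{C}$ is connected, and it is a tree by (ii). So the Galois group of $k$ stabilizes an edge or a vertex. A stable edge gives a point of $C$ which is purely inseparable over $k$. Suppose that $C_1$ is stable. There is a unique divisor $D=\sum a_iC_i$ with $D\cdot C_1=\det M$ and $D\cdot C_j=0$ for $j>1$. By uniqueness, $D$ descends to $Y$. Hence $C_1$ descends to a curve over $k$ with a line bundle of odd degree, and this curve has a point of odd degree.
\end{proof}

\section{Injectivity in Dimension $2$}\label{sec:dim2}

\begin{thm}\label{TH:dim2}
Let $R$ be an excellent normal semilocal domain of dimension $\leq 2$ with odd class groups, and let $(A,\sigma)$ be an Azumaya $R$-algebra with involution. Then $W(A)\to W(A_F)$ is injective.
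\end{thm}

\subsection{Witt Groups with Support}
For a quasi-affine noetherian $R$-scheme $S$, let $\DD(S)$ be the category of perfect complexes of $A_S$-modules, with the duality given by $\sigma$. Let $\DD_Z(S)$ consist of the complexes supported on a closed subset $Z$. We write $K_0(S)$, $W^i(S)$ and $W^i_Z(S)$ for the associated groups, \emph{suppressing $A$}. Thus $W^0$ and $W^{-2}$ are the Witt groups of hermitian and of skew-hermitian spaces; see \cite{Ba}. We use the following standard facts.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} A flat affine morphism $S'\to S$ which is an isomorphism over a closed subscheme $Z$ induces an equivalence $\DD_Z(S)\simeq\DD_Z(S')$ \cite[2.6.3]{TT}.
\item\label{W2} The quotient $\DD(S)/\DD_Z(S)$ is a dense subcategory of $\DD(S\smallsetminus Z)$. The cokernel of $K_0(S)\to K_0(S\smallsetminus Z)$ embeds naturally in $K_{-1}(\DD_Z(S))$ \cite{TT}, \cite{Sc}. If this cokernel is odd torsion, then its Tate cohomology vanishes. Balmer's localization theorem and cofinality \cite[Appendix~A]{HS} then give an exact sequence
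\[
W^{-1}(S\smallsetminus Z)\xrightarrow{\partial}W^0_Z(S)\to W^0(S)\to W^0(S\smallsetminus Z).
\]
\item\label{W3} A function $f$ has a Koszul class $\kappa(f)$ of degree $1$, the cone of the symmetric morphism $f:\OO_S\to\OO_S$. It is supported on $f=0$, and it vanishes if the support is forgotten. Such classes act on the groups above \cite{GN}. An invertible linear substitution in $(f,g)$ multiplies $\kappa(f)\kappa(g)$ by $\langle\det\rangle$.
\item\label{W4} If $S$ is regular of dimension $1$, then $W^{-1}(S)$ is generated by the groups $W^{-1}_y(S)$ with $y$ closed, since odd Witt groups of semisimple algebras vanish. A uniformizer $\varpi$ at $y$ gives a d\'evissage isomorphism $W^{-2}(k(y))\cong W^{-1}_y(S)$. It sends the reduction of a form $b$ defined near $y$ to $\kappa(\varpi)b$; see \cite{Gi}, \cite{Fi3}.
\end{enumerate}

\subsection{The Henselian Case}
Let $R$ be as in Theorem~\ref{TH:dim2}, and let $\OO$ be its henselization at a maximal ideal of height $2$. Write $k$, $K$ and $S^\circ$ for the residue field, the fraction field and the punctured spectrum of $\OO$.

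\begin{lem}\label{LM:branch}
For every closed point $y\in S^\circ$, there are a finite \'etale local $\OO$-algebra $\OO'$ and a prime $y'$ over $y$, with $k(y')=k(y)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\dv f=my'$ for some $f\in\OO'$ and some odd $m$;
\item the cokernel of $K_0(\OO')\to K_0(k(y))$ is odd torsion;
\item $W^{-2}(k(y))$ is generated by the classes $\langle g\rangle b$ with $g\in\OO'\smallsetminus y'$ and $b\in W^{-2}(\OO')$.
\end{enumerate}
\end{lem}

\begin{proof}
The normalization $D$ of $\OO/y$ is a henselian discrete valuation ring, finite over $\OO$. Let $l$ be its residue field and $k'$ the separable closure of $k$ in $l$. Let $\OO'$ be the finite \'etale local $\OO$-algebra with residue field $k'$. The inclusion $k'\subseteq l$ lifts to $\OO'\to D$, and we let $y'$ be the kernel. Assertion (i) holds because $\Cl(\OO')$ embeds in $\Cl(\OO^{\sh})$.

For a henselian local ring, $K_0$ and $W^{-2}$ agree with those of the residue field. The cokernel of $K_0(k')\to K_0(l)$ is killed by the odd number $[l:k']$, and $K_0(D)\to K_0(k(y))$ is onto. This proves (ii).

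The Gersten--Witt complex of $D$ is exact \cite[Theorem~9.6]{BFP}, so
\[
W^{-2}(k(y))=W^{-2}(D)+\langle\varpi\rangle W^{-2}(D)
\]
for a uniformizer $\varpi$ of $D$. Every square class of $k(y)$ is represented in $\OO'\smallsetminus y'$. So (iii) will follow once $W^{-2}(k')\to W^{-2}(l)$ is shown to be onto. We may assume that the purely inseparable extension $l/k'$ is simple. Let $b$ be a form over $l$. Its two pullbacks to $l\otimes_{k'}l$ agree modulo nilpotents, so they are isometric. Base change and \eqref{EQ:Scharlau} now give $(s_*b)_l=b$.
\end{proof}

\begin{lem}\label{LM:henselian}
The map $W^0(\OO)\to W^0(K)$ is injective, and the cokernel of $K_0(\OO)\to K_0(S^\circ)$ is odd torsion.
\end{lem}

\begin{proof}
Let $Y$ be a resolution of $\Spec\OO$ and $z\in Y$ a closed point of odd degree $d$ (Lemma~\ref{LM:odd-point}). Let $V$ be a hermitian space over $\OO$ which is hyperbolic over $K$. Its scheme of Lagrangians is proper and $Y$ is regular, so this scheme has a $k(z)$-point. By \eqref{EQ:Scharlau} and \ref{H1}, it has a $k$-point. By smoothness, it has an $\OO$-point.

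A class $c\in K_0(K)$ is determined by its ranks on the components of the center of $A_K$. These components correspond to those of the center of $A_\OO$, which is normal. Extend $c$ to a perfect complex of $A_Y$-modules, pull it back to $z$, restrict scalars to $k$, and lift to $K_0(\OO)$. Comparing ranks shows that the result maps to $dc$.

The kernel of $K_0(S^\circ)\to K_0(K)$ is generated by the groups $K_0(k(y))$ with $y$ closed. By Lemma~\ref{LM:branch}(ii), it remains to consider the class of $Q\otimes_{\OO'}k(y')$, where $Q$ is a projective $A_{\OO'}$-module. By Lemma~\ref{LM:branch}(i), $m$ times this class is $[Q/fQ]=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{TH:dim2}}
Let $X=\Spec R$, let $\Sigma$ be the set of points of height $2$, and let $X^h=\bigsqcup_{x\in\Sigma}\Spec R_x^h$. Suppose that $\alpha\in W^0(X)$ vanishes over $F$.

\Step{1}
By \ref{W1} and \ref{W2}, the cokernel of $K_0(X)\to K_0(X\smallsetminus\Sigma)$ embeds in the corresponding cokernel for $X^h$. Both are therefore odd torsion, by Lemma~\ref{LM:henselian}. So the sequence of \ref{W2} is exact for $X$ and for $X^h$.

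The scheme $X\smallsetminus\Sigma$ is regular of dimension $\leq1$, so a generic Lagrangian extends to it. Thus $\alpha$ comes from a class $\beta\in W^0_\Sigma(X)=W^0_\Sigma(X^h)$. By Lemma~\ref{LM:henselian}, $\alpha$ vanishes on $X^h$. Hence $\beta$ lies in $\partial W^{-1}(X^h\smallsetminus\Sigma)$.

\Step{2}
Fix $x\in\Sigma$, let $\OO=R^h_x$, and let $y$ be a closed point of its punctured spectrum. Take $\OO'$, $y'$ and $f$ from Lemma~\ref{LM:branch}, and let $\pi_*$ be the transfer given by the trace $\OO'\to\OO$. Since $k(y')=k(y)$, it maps $W^{-1}_{y'}$ isomorphically onto $W^{-1}_y$. At $y'$, the element $f$ is a uniformizer times a square, so it has the same Koszul class as a uniformizer. By \ref{W4} and Lemma~\ref{LM:branch}(iii), the group $W^{-1}_y$ is generated by the classes $\pi_*(\langle g\rangle\kappa(f)b)$.

The map $\partial$ is computed by taking cones, and it commutes with $\pi_*$. Consequently, $\beta$ is a sum of classes of the form
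\begin{equation}\label{EQ:generator}
\pi_*\big(\kappa(f)\kappa(g)b\big)\in W^0_x(X^h)=W^0_x(X),
\end{equation}
where $b\in W^{-2}(\OO')$ and $f,g$ is a system of parameters of $\OO'$. (If $g$ is a unit, the class is zero.) We show that each of them vanishes in $W^0(X)$.

\Step{3}
By the local structure of \'etale morphisms, there are a monic $\phi\in R[t]$ and a maximal ideal $\fq$ of $T=R[t]/(\phi)$ such that $\phi'(t)\notin\fq$, $T_\fq^h=\OO'$, and $f,g,b$ are defined over $T_\fq$. On the factor $\OO'$ of $T\otimes_R\OO$, the functional $s$ of \ref{subsec:torsors} is $z\mapsto\mathrm{Tr}(z/\phi'(t))$. After scaling $b$ by $\phi'(t)$, the class \eqref{EQ:generator} becomes $s_*\xi$, where
\[
\xi=\kappa(f)\kappa(g)b\in W^0_\fq(\OO')=W^0_\fq(T_\fq)=W^0_\fq(T).
\]
It suffices to show that $\xi$ vanishes in $W^0(T)$.

The ideal $\fq(f,g)T_\fq$ contains a power of $\fq$. So there is $f'\in T$ which is congruent to $f$ modulo this ideal and lies in no other maximal ideal of $T$. Write $f'=uf+vg$ with $u\equiv1$ modulo $\fq$. Then $u$ is a square in $\OO'$, so $\xi=\kappa(f')\kappa(g)b$ by \ref{W3}.

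The scheme $Z=\Spec T/f'T$ is local with closed point $\fq$. Hence $W^0_Z(T)=W^0_Z(T_\fq)$ by \ref{W1}. The image of $\xi$ in the latter group is zero, because the support of $\kappa(g)$ has been forgotten. As $W^0_\fq(T)\to W^0(T)$ factors through $W^0_Z(T)$, we conclude that $\alpha=0$. \qed

\section{Smooth Base Change}\label{sec:smooth}

The next result needs no assumption on the singularities of the base.

\begin{prp}\label{PR:smooth}
Let $B$ be a domain which is smooth over a ring $R_0$, and let $R$ be its semilocalization at primes $x_1,\dots,x_m$. Let $\eta_j$ be the generic point of the component through $x_j$ of the fibre of $\Spec B\to\Spec R_0$. Let $(A,\sigma)$ be an Azumaya $R$-algebra with involution. Then a $\uU$-torsor $E$ over $R$ which is trivial over the semilocalization at $\eta_1,\dots,\eta_m$ is trivial.
\end{prp}

\begin{proof}
After localizing $B$, we may assume that $(A,\sigma)$ and $E$ are defined over $B$, and that $E$ is trivial over $B[1/f]$ with $f\notin\bigcup_j\eta_j$. Let $r$ be the relative dimension of $B$. If $r=0$, there is nothing to prove.

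\Step{1}
The smooth $R$-scheme $\Spec(B\otimes_{R_0}R)$ has the diagonal section $\Delta$. Choose functions $t_1,\dots,t_r$ giving a basis of its conormal module. They are regular parameters of the closed fibres at the points $\Delta(x_j)$, and $f\otimes1$ is nonzero in these regular local rings. A nonzero element has finitely many prime factors. So we can choose $n_r,\dots,n_2$ in turn such that $f\otimes1$ remains nonzero in these rings modulo all the $t_i-t_1^{n_i}$, $i\geq2$.

Near $\Delta$, these equations define an affine $R$-curve $C$ on which $t=t_1$ is \'etale. It comes with a morphism $\rho:C\to\Spec B$. The scheme of isomorphisms between $\rho^*(A,\sigma)$ and $(A,\sigma)\otimes_R\OO_C$ is smooth and affine over $C$, and it has a section over $\Delta$. After replacing $C$ with an \'etale neighborhood of $\Delta$, we may identify these two algebras. Then $\rho^*E$ is a torsor under the constant group $\uU_C$. It restricts to $E$ on $\Delta$ and is trivial away from $Z=\{t^2\rho^*f=0\}$. Shrinking $C$ around $\Delta$, we may assume that $Z$ is quasi-finite over $R$.

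\Step{2}
By Zariski's Main Theorem, $Z$ is open in a finite $R$-scheme $\bar{Z}$, in which $\Delta$ is closed. Choose a function $h$ on $\bar{Z}$ which vanishes on $\Delta$, agrees with $t$ to first order on the closed fibres at the points $\Delta(x_j)$, and equals $1$ at the other closed points. Extend $h|_Z$ to $C$. Then $h:C\to\mathbb{A}^1_R$ is \'etale along $\Delta$.

Let $O$ be the semilocalization of $\mathbb{A}^1_R$ at the points $(x_j,0)$, and let $C'$ be that of $C$ at the points $\Delta(x_j)$. The fibre of the finite morphism $\bar{Z}\to\mathbb{A}^1_R$ over $(x_j,0)$ is the reduced rational point $\Delta(x_j)$. By Nakayama's Lemma, $Z'=Z\cap C'$ maps isomorphically onto a closed subscheme $Z_1$ of $O$. Moreover, $Z'$ is open in $C'\times_OZ_1$ and contains its closed points, so the two are equal.

By patching along the flat morphism $C'\to O$, the torsor $\rho^*E$ descends to a torsor on $O$ which is trivial away from $Z_1$. Denote the coordinate of $\mathbb{A}^1_R$ again by $t$. Since $\bar Z$ is finite, $Z_1$ is contained in the zero locus of a monic $\phi\in R[t]$, and $\phi(0)=0$. Write $E=\Isom(V_0,V)$. Spreading out, we obtain $g\in R[t]$ with $g(0)\in R^\times$ and a class
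\[
\xi\in W(A[t,g^{-1}])
\]
which vanishes when $\phi$ is inverted and satisfies $\xi(0)=[V]-[V_0]$.

\Step{3}
Choose a monic $q\in R[t]$ of degree $>\deg(\phi g)$ which is prime to $\phi g$ modulo each maximal ideal of $R$. Then $tq$ and $g$ generate the unit ideal of $R[t]$. The ring $R[t]/(\phi)$ is semilocal, so $tq+gw$ is a unit in it for some $w\in R[t]$ of degree $<\deg\phi$. Put
\[
T=R[\lambda][t]/(tq+\lambda gw).
\]
The polynomial here is monic in $t$, and $g$ is a unit in $T$. So we can form $s_*(\xi_T)\in W(A[\lambda])$.

At $\lambda=1$, the element $\phi$ is a unit, so this class vanishes. At $\lambda=0$, the algebra $T$ becomes $R\times R[t]/(q)$, and $\phi$ is a unit in the second factor. The class thus becomes $\langle u\rangle\xi(0)$ for a unit $u$. Karoubi's theorem states that $W(A[\lambda])=W(A)$ for every ring with involution containing $\frac12$ \cite{Oj2}. Hence $\xi(0)=0$, and $E$ is trivial by \ref{H1}.
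\end{proof}

\section{Necessity of the Condition on Class Groups}\label{sec:necessity}

\begin{proof}[Proof of Theorem~\ref{TH:necessary}]
After replacing $R$ with a local ring of an \'etale $R$-algebra, we may assume that $(R,\fm)$ is local and has a Weil divisor $L$ whose class $\gamma$ is not killed by any odd integer. Let $\fa\subseteq\fm$ define the locus where $L$ is not Cartier. It has height $\geq2$.

\Step{1}
Given a class $\delta\in\Cl(R)$, let $N$ be the corresponding reflexive module of rank $1$. Choose nonzero $s_1,s_2\in\fa N$ whose divisors have no common component. The divisor of $s_1+us_2$ on $\Spec R[u]$ has class $\delta$. It is prime, since it has no vertical component and its generic fibre is a reduced point. It contains $V(\fa R[u])$ by Nakayama's Lemma, so it survives in $R[u]_{\fm R[u]}$.

Replace $R$ with this local ring twice, for $\delta=2\gamma$ and for $\delta=-2\gamma$. This changes neither $\dim R$ nor the order of $\gamma$. We obtain distinct prime divisors $D,D'$ containing $V(\fa)$, and elements $f\in\fm$, $a\in F^\times$ with
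\[
\dv f=D+D',\qquad \dv a=D-2L.
\]
Over $R[1/f]$, the module $J=\OO(-L)$ is invertible and the form $z\mapsto az^2$ on $J$ is unimodular. Embed it as an orthogonal summand of a hyperbolic space $\mathbb{H}^n$. Let $g\in\mathbf{O}_{2n}(R[1/f])$ be the reflection along $J$. Its spinor norm over $F$ is $a$.

\Step{2}
Let
\[
B=R[t,v]/(t(1-t)-vf).
\]
This is a smooth $R$-algebra with $B[1/f]=R[1/f][t]$, so it is a normal domain. The locus $f=0$ is the disjoint union of the schemes $Z_i=\{f=0,\ t=i\}\cong\mathbb{A}^1_{R/fR}$ for $i=0,1$. Let $D_i,D'_i\subseteq Z_i$ be the prime divisors over $D,D'$. Let $R'$ be the semilocalization of $B$ at the primes $\fq_i=(\fm,t-i)$. Then $\dim R'=\dim R$.

A divisor on $\Spec R'$ has a pair of local classes in $\Cl(B_{\fq_0})\times\Cl(B_{\fq_1})$, a group containing $\Cl(R)^2$. The group $\Cl(R')$ is generated by $\Cl(R)$ and the $D_i,D'_i$. Their pairs of local classes are $(\delta,\delta)$, $(\pm2\gamma,0)$ and $(0,\pm2\gamma)$. In any combination of these, the difference of the two entries lies in $2\Z\gamma$. Since $\gamma\notin2\Z\gamma$, \emph{no divisor has local classes $(\gamma,0)$}.

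\Step{3}
Cover $\Spec R'$ by the open sets $X_i=\Spec R'\smallsetminus Z_{1-i}$. Glue two copies of $\mathbb{H}^n$ along $X_0\cap X_1=\Spec R'[1/f]$ by means of $g$. The resulting form is generically hyperbolic.

Suppose that it is hyperbolic. Then $g=g_0g_1$ with $g_i\in\mathbf{O}_{2n}(X_i)$. Let $c$ represent the spinor norm of $g_1$ over the fraction field of $R'$. The orthogonal group of a local ring is generated by reflections. So $c$ is a unit times a square at every point of $X_1$, and $c/a$ is a unit times a square at every point of $X_0$. It follows that $\dv c=D_0-2L'$ for a divisor $L'$ which is principal at $\fq_1$ and linearly equivalent to $L$ at $\fq_0$. This contradicts Step~2.
\end{proof}

\begin{example}\label{EX:dim3}
In dimension $3$, odd class groups do not imply (GS). By the Noether--Lefschetz Theorem, there is a positive definite real quartic form $h$ in four variables which defines a smooth complex surface $\Sigma$ with $\Pic\Sigma=\Z\cdot\OO(1)$. Let $R$ be the local ring of the real cone $h=0$ at its vertex.

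Since $\HH^1(\Sigma,\OO(n))=0$ for all $n$, the Picard group of the blow-up of $\Spec R^{\sh}$ at its closed point embeds in $\Pic\Sigma$. It is thus generated by the exceptional divisor, so $R^{\sh}$ is factorial. The cone has no smooth real point, so $F$ is not formally real. Hence the form $2^m\langle1\rangle$ is hyperbolic over $F$ for some $m$. It is not hyperbolic over the residue field $\mathbb{R}$.
\end{example}

\section{The Grothendieck--Serre Conjecture over Singular Rings}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{TH:main}]
Cases (1) and (2) are Corollary~\ref{CR:regular} and Theorem~\ref{TH:quotient}.

In case (3), use the notation of Proposition~\ref{PR:smooth}. The semilocalization at the $\eta_j$ is excellent of dimension $\leq2$, and it has odd class groups by Lemma~\ref{LM:criterion}. By Theorem~\ref{TH:dim2}, \ref{H1} and Proposition~\ref{PR:smooth}, generically trivial $\uU$-torsors over $R$ are trivial. The same holds over every semilocal domain essentially smooth over $R$. Hence $R$ has odd class groups, by Theorem~\ref{TH:necessary}.

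By \ref{H2}, the statement for $G$ will follow if the kernel of $\Br R\to\Br F$ has no $2$-torsion. We recall Grothendieck's argument \cite[\S1]{Gr}. This kernel embeds in $\HH^1_{\et}(R,\mathcal{D}iv)$, where $\mathcal{D}iv$ is the sheaf of Cartier divisors. The sheaf of Weil divisors has trivial $\HH^1_{\et}$, and its quotient by $\mathcal{D}iv$ has stalks $\Cl(R^{\sh}_\fp)$. So $\HH^1_{\et}(R,\mathcal{D}iv)$ is odd torsion, as required.

The last assertion of the theorem follows from Lemma~\ref{LM:odd-cover}, Proposition~\ref{PR:odd-descent} and Remark~\ref{RM:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CR:iff}]
The condition is necessary by Theorem~\ref{TH:necessary}. Assume that $R$ has odd class groups, and let $R'$ be a semilocal domain essentially smooth over $R$. In case (a), apply Theorem~\ref{TH:main}(3).

In case (b), there is a chart $Q\to R$, where $Q$ is a sharp, fine and saturated monoid of some rank $r$. The ideal $I$ generated by $Q\smallsetminus\{0\}$ is proper, and $R/I$ is regular of dimension $\dim R-r$. We have $\Cl(R)\cong\Cl(Q)$ \cite[\S12.6]{GR}, so the finitely generated group $\Cl(Q)$ has odd order. The valuations attached to the facets of $Q$ therefore identify $Q$ with $\mathbb{N}^r\cap Q^{\mathrm{gp}}$, where $Q^{\mathrm{gp}}$ has odd index in $\Z^r$.

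The ring $S=R\otimes_{\Z[Q]}\Z[\mathbb{N}^r]$ is a finite local extension of $R$ of odd generic rank. Its quotient by the $r$ variables is $R/I$, so it is regular. Then $S\otimes_RR'$ is regular too, and one of its components is a finite extension of $R'$ of odd degree. The last assertion of Theorem~\ref{TH:main} applies.

In case (c), let $y\in\Spec S_i$ have inertia group $\Gamma_y$ and image $\fp\in\Spec R$. Then $R^{\sh}_\fp=((S_i)^{\sh}_y)^{\Gamma_y}$. If the nilpotent group $\Gamma_y$ had even order, it would have a quotient of order $2$. This would give a connected double cover of $\Spec R^{\sh}_\fp$ that is \'etale in codimension $1$. As the units of $R^{\sh}_\fp$ are squares, we would get an element of order $2$ in $\Cl(R^{\sh}_\fp)$. So all the $\Gamma_y$ have odd order. Since $\Spec S_i^{\Gamma_y}\to\Spec R$ is \'etale near the image of $y$, the ring $R$ has odd quotient singularities. Then so does $R'$, and Theorem~\ref{TH:main}(2) applies.
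\end{proof}

\end{document}
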